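# Integration by parts and essential self-adjointness for degenerate diffusion measures on path spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** The integration by parts formula of Elworthy, Le Jan and Li defines an Ornstein–Uhlenbeck operator on the path space of a diffusion of constant rank on a compact manifold. This operator is shown to be essentially self-adjoint on smooth cylindrical functions, as is the usual operator on Riemannian path space. It follows that Markov uniqueness holds, and that the formula characterises the Sobolev space. All three conclusions can fail when the rank varies.

**Résumé.** En rang constant, l'opérateur d'Ornstein–Uhlenbeck sur l'espace des chemins d'une diffusion est essentiellement auto-adjoint sur les fonctions cylindriques. L'hypothèse sur le rang ne peut être supprimée.

---

**A.** Let $\{x_t:0\le t\le T\}$ solve
$$dx_t=X(x_t)\circ dB_t+A(x_t)\,dt,\qquad x_0=o,\tag{1}$$
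on a compact manifold $M$, with smooth coefficients and $B$ a Brownian motion on $\mathbb R^m$. Except in §G, the maps $X(x):\mathbb R^m\to T_xM$ have constant rank. Let $P_t$ be the orthogonal projection onto $(\ker X(x_t))^\perp$, and put
$$Q_t=1-P_t,\qquad \beta_t=\int_0^tP_s\,dB_s,\qquad H=L^2([0,T];\mathbb R^m).$$
Write $D$, $\delta$ and $N=\delta D$ for the Malliavin derivative, its adjoint and the number operator.

Let $\mu$ be the law of $x$. We identify $L^2(\mu)$ with the square integrable $x$-measurable Wiener functionals, and write $\Pi$ for conditional expectation given the whole path $x$. Let $\mathrm{Cyl}$ be the space of smooth functions of finitely many $x_{t_i}$.

If $W_t$ is the conditional expectation of the derivative flow of (1), the path space formula of [ELL96] reads
$$\mathbb E\,df\Big(W_\cdot\int_0^\cdot W_s^{-1}X(x_s)h_s\,ds\Big)=\mathbb E\,f\int_0^T\langle h_s,d\beta_s\rangle,\qquad h\in H,\tag{2}$$
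for $f$ of class $C^1$ with bounded derivative. For $f\in\mathrm{Cyl}$ the left side is $\mathbb E\langle\nabla f,h\rangle$, where
$$\nabla f=\Pi Df .$$
So $\nabla|_{\mathrm{Cyl}}$ has a closure $\bar\nabla$ in $L^2(\mu)$. We shall prove the following.

**Theorem 1.** *The operator $\nabla^*\nabla$ is essentially self-adjoint on $\mathrm{Cyl}$ in $L^2(\mu)$. So is $\nabla^*\mathcal M\nabla$, for every metric $\mathcal M$ which is admissible in the sense of §C. This includes the Ornstein–Uhlenbeck operator of [DR92] on the path space of any compact Riemannian manifold.*

In particular these operators have just one self-adjoint extension generating a Markov semigroup (Markov uniqueness). We also obtain the exact range of validity of (2), written for a product $fg$.

**Theorem 2.** *Let $f\in L^2(\mu)$ and $u\in L^2(\mu;H)$. Then*
$$\mathbb E\big(g\langle u,h\rangle+f\langle\nabla g,h\rangle\big)=\mathbb E\,fg\int_0^T\langle h_s,d\beta_s\rangle\quad\text{for all }g\in\mathrm{Cyl},\ h\in H\tag{3}$$
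*if and only if $f\in\mathrm{Dom}\,\bar\nabla$ and $u=\bar\nabla f$.*

**Theorem 3.** *Without constant rank, Theorems 1 and 2 and Markov uniqueness can all fail, even for real analytic coefficients satisfying Hörmander's condition.*

**Remarks:** (i) The closest earlier work is that of Elworthy and Li [EL07], [EL]. They list essential self-adjointness and Markov uniqueness as open, already for Brownian motion. Under a boundedness condition $(M_0)$ on $W$, they show that Markov uniqueness is equivalent to equality of the weak and strong Sobolev spaces. They prove Markov uniqueness when there is no redundant noise. Neither hypothesis is used here.

(ii) Essential self-adjointness was known for paths and loops on Lie groups and for certain submanifolds of Wiener space, by work of Aida described in [EL07]; see also [Aco94]. Later work on integration by parts in degenerate settings includes [CGT] and [Üst]. I know of no earlier solution of the uniqueness problems in (i).

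(iii) The proof rests on causality: $P_t$ depends only on the past. If later times carry much greater weight in the number operator, a localised version of $\Pi$ almost commutes with the powers of that operator (§§D, E). These powers can then serve as mollifiers (§F).

---

**B.** We first need a class of functionals on which $\nabla$ can be iterated. Throughout, $K$ is a separable Hilbert space, tensors carry the Hilbert–Schmidt norm $|\cdot|$, and $\|\cdot\|$ is the $L^2$ norm or the corresponding operator norm. Put $I(Z)=\int_0^TZ_t\,dB_t$, and write the Itô representation as $G=\mathbb EG+I(G')$.

We use the following standard facts [Nua]. The operators $D$ and $\delta$ are continuous on $\mathbb D^\infty$. If $G\in\mathbb D^\infty(K)$, then $G'_t=\mathbb E(D_tG|\mathcal F_t)$, and $G'\in\mathbb D^\infty(H\otimes K)$ by the Burkholder and Meyer inequalities. Also $DG=0$ a.s. on $\{G=0\}$.

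The filtering identity of [EY93], [ELL99] is
$$\Pi G=\mathbb EG+I(P\,\Pi G').\tag{4}$$
To see it, take the stochastic exponentials of $\int\langle h,dB\rangle$ and $\int\langle h,d\beta\rangle$. The second is $x$-measurable. Used as densities they give $x$ the same law, by Girsanov's theorem and $XP=X$. So $\Pi$ maps the first to the second. By density $\Pi$ preserves $\mathcal F_t$-measurability and (4) holds. In particular, if $f$ is $x$-measurable then so is $f'$, and $f'=Pf'$.

Let $\mathcal S(K)$ consist of the $x$-measurable elements of $\mathbb D^\infty(K)$, and let $\mathcal S_0(K)$ be the closure of $\mathrm{Cyl}\otimes K$ in it. On $\mathcal S$ the operator $\nabla=\Pi D$ is a derivation, and $\nabla f=0$ a.s. on $\{f=0\}$. By (4), for adapted $w=Pw\in\mathcal S(H\otimes K)$,
$$\nabla_sI(w)=w_s+\int_s^TP_t\nabla_sw_t\,dB_t.\tag{5}$$

Embed $M$ in $\mathbb R^d$, extend the coefficients smoothly, and write (1) in Itô form as $dx=X(x)\,dB+b(x)\,dt$. By constancy of rank, the pseudo-inverse $Y$ of $X$ is smooth on $M$. We have
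$$P_t=(YX)(x_t),\qquad d\beta=Y(x)(dx-b(x)\,dt).$$
Apply (4) to the linear equation for $D_sx_t$. This gives
$$\nabla_sx_t=1_{s\le t}\,W_tW_s^{-1}X(x_s),\qquad dW=(\partial_WX)(x)\,d\beta+(\partial_Wb)(x)\,dt,\quad W_0=1.\tag{6}$$
On $T_oM$ this $W$ is the one in (2).

Set $dx^0=dt$. Let $\mathcal P$ be the smallest algebra of real processes which is stable under $y\mapsto\int_0^\cdot y\,dx^i$ for $0\le i\le d$, and which contains

- the processes $g(x_t)$ with $g$ smooth;
- the entries of solutions of matrix equations $dU=\sum_{i=0}^dg_i(x)U\,dx^i$, $U_0=1$, with $g_i$ smooth.

By Itô's formula, every $y\in\mathcal P$ satisfies $dy=\sum y^i dx^i$ with $y^i\in\mathcal P$. The entries of $U^{-1}$, $P$, $\beta$ and $W$ lie in $\mathcal P$.

The usual estimates show that $\sup_t|D^jy_t|$ has all moments for $y\in\mathcal P$, and that the Riemann sums and Picard iterates defining these processes converge in $\mathbb D^\infty$. Hence $y_t\in\mathcal S_0$. Likewise $\Pi G\in\mathcal S_0$ when $G$ is a polynomial in increments of $B$, since by (4) it is a sum of iterated integrals of step functions against $\beta$.

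Applying (4) to the rule for differentiating an Itô integral gives, for $s<t$,
$$\nabla_s\int_0^ty\,dx=y_sX(x_s)+\int_s^t\nabla_sy_r\,dx_r+\int_s^ty_r\,d_r\nabla_sx_r .$$
Use this, (6), and variation of constants for $\nabla_sU$. By induction over the construction of $\mathcal P$, each component of $\nabla_sy_t$ is $1_{s\le t}$ times a finite sum of products $y^1_sy^0_t$ with $y^0,y^1\in\mathcal P$. Iterating, with $\nabla_{\mathbf s}=\nabla_{s_1}\cdots\nabla_{s_j}$, we obtain:

**(B1)** *For $y\in\mathcal P$, $\nabla_{\mathbf s}y_t$ vanishes unless $\max s_i\le t$. For each ordering of $s_1,\dots,s_j$ in $[0,t]$, its components are finite sums of products $y^1_{s_1}\cdots y^j_{s_j}y^0_t$ with all $y^i\in\mathcal P$.*

Next fix $h\in H$ and set $c_t=\nabla_hP_t$. For $f\in\mathcal S(K)$ define
$$\mathcal R(f)=D_hf-\nabla_hf-\delta(c\,Df).$$
Since $f'=Pf'$, we have $P\nabla_hf'=\nabla_hf'-cf'$. So (5) gives
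$$D_hf-\nabla_hf=I(D_hf'-\nabla_hf'+cf').$$
On the other hand $D_rf=f'_r+\int_r^TD_rf'_t\,dB_t$, and $c$ is adapted. Exchanging two divergences gives
$$\delta(c\,Df)=I(cf')+\int_0^T\delta(c\,Df'_t)\,dB_t .$$
Thus $\mathcal R(f)=I(\mathcal R(f'))$. By induction, for all $f$ and $K$ at once, $\mathcal R(f)$ is orthogonal to every chaos. Therefore
$$\nabla_sf=D_sf-\delta\big((\nabla_sP)\,Df\big),$$
and we conclude:

**(B2)** *$\nabla$ maps $\mathcal S(K)$ continuously into $\mathcal S(H\otimes K)$.*

**Remark:** The covariant derivative $P_t\nabla$ in (5) corresponds to the damped Markovian connection of Cruzeiro and Fang, used in [EL07]. For deterministic integrands against $\beta$, formula (5) also appears in [Üst].

---

**C.** The processes in $\mathcal P$ are unbounded, so we must localise. For $J=[u,v]$ put
$$x_J=x_v-x_u,\qquad \mathbb X_J=\int_u^v(x_r-x_u)\otimes dx_r,\qquad \xi_J=\big(|J|^{-2/5}x_J,\ |J|^{-4/5}\mathbb X_J\big).$$
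Define
$$\rho=\sum_J|\xi_J|^{12},$$
where the sum is over the dyadic subintervals of $[0,T]$. Every $\mathbb D^\infty$ seminorm of $\xi_J$ is $O(|J|^{1/10})$, and $\sum_J|J|^{6/5}<\infty$. Hence $\rho\in\mathcal S_0$.

On $\{\rho\le R\}$, dyadic chaining bounds the $\frac25$-Hölder rough path norm of $(x,\mathbb X)$. We use the basic estimates for controlled rough paths [FH, Chapters 4–8]. Smooth functions, products, rough integrals and solutions of linear equations are controlled, with norms bounded in terms of the data and the rough path norm. For adapted integrands the rough and Itô integrals agree a.s.

Consequently, for $y,z\in\mathcal P$ there is a constant $C$ such that, a.s. on $\{\rho\le R\}$ and for all $J=[u,v]$,
$$|y_u|\le C,\qquad|y_v-y_u|\le C(|x_J|+|J|^{4/5}),\qquad\Big|\int_u^v(y_r-y_u)\,dz_r\Big|\le C(|\mathbb X_J|+|J|^{6/5}).\tag{7}$$

We now estimate $\nabla^j\xi_J$ on this set. By (B1) and (7), $|\nabla_{\mathbf s}x_J|\le C(|x_J|+|J|^{4/5})$ if no $s_i$ lies in $J$. The remaining $\mathbf s$ have measure $O(|J|)$, and for them $|\nabla_{\mathbf s}x_J|\le C$.

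Differentiating Riemann sums, as (B2) permits, gives
$$\nabla_{\mathbf s}\mathbb X_J=\sum\int_{(u,v]}(\nabla_{\mathbf s'}x_{r-}-\nabla_{\mathbf s'}x_u)\otimes d_r\nabla_{\mathbf s''}x_r .$$
The sum is over the splittings of $\mathbf s$ into two subsequences, and the two processes can jump only at $\max\mathbf s'$ and $\max\mathbf s''$. By (B1) and (7), the sum is bounded by

- $C(|\mathbb X_J|+|J|^{6/5})$ if no $s_i$ lies in $J$;
- $C|J|^{2/5}$ if exactly one does, which happens on a set of measure $O(|J|)$;
- $C$ otherwise, which happens on a set of measure $O(|J|^2)$.

Taking $L^2$ norms in $\mathbf s$ yields $|\nabla^j\xi_J|\le C(|\xi_J|+|J|^{1/10})$. Hence
$$|\nabla^j\rho|\le C\sum_J\big(|\xi_J|^{12}+|J|^{6/5}\big)\le C'\qquad\text{on }\{\rho\le R\}.$$

Call $f\in\mathcal S(K)$ *tame* if each $|\nabla^jf|$, $j\ge0$, is essentially bounded on each set $\{\rho\le R\}$. Fix a smooth $\varphi:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. We have shown:

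**(C1)** *The functions $\chi_R=\varphi(\rho/R)$ are tame and belong to $\mathcal S_0$. They tend to $1$ in $\mathbb D^\infty$ as $R\to\infty$.*

A random symmetric operator $\mathcal M$ on $H$ is an *admissible metric* if $\mathcal M-1$ is tame with values in the Hilbert–Schmidt operators, and $\mathcal M\ge c_R>0$ on each $\{\rho\le R\}$. Put
$$\mathcal Lf=\nabla^*\mathcal M\nabla f=\Pi\delta(\mathcal M\nabla f),\qquad f\in\mathcal S.$$
This operator is symmetric and non-negative. By (B2) it is continuous from $\mathcal S$ to $L^2(\mu)$.

**Remarks:** (i) The choice $\mathcal M=1$ is admissible. For Riemannian Brownian motion, embed $M$ isometrically and let $X(x)$ be the projection onto $T_xM$, with $A=0$. Then $\frac D{dt}W_t=-\frac12\mathrm{Ric}\,W_t$ [EY93]. Parallel translation is the restriction of the solution of $dU=[\circ dP,P]U$, $U_0=1$. By variation of constants, the gradient defined by parallel translation is $(1+V)\nabla f$, where
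$$(Vh)_s=\tfrac12\int_s^TU_sU_t^{-1}\mathrm{Ric}_{x_t}P_th_t\,dt.$$
By (B1) and (7), $V$ is tame. It is a Volterra operator with bounded kernel, so $(1+V)^{-1}$ is uniformly bounded. Thus $\mathcal M=(1+V)^*(1+V)$ is admissible, and $\mathcal L$ is the operator of [DR92].

(ii) The use of Besov norms as smooth Wiener functionals goes back to Airault and Malliavin. Aida has used rough path versions of them for localisation.

---

**D.** We now compare the derivatives $\nabla^j$ with weighted Sobolev norms on Wiener space. Iterated Itô integrands of an element of $\mathcal S(K)$ lie in $\mathcal S(H^{\otimes n}\otimes K)$. Statements about them are read for almost all values of their time variables.

Fix $R$ and an integer $k\ge1$. Using the versions in (B1), let $\Omega_t$ be the event that $|\nabla_{\mathbf s}P_r|\le\ell$ for all $r\le t$ and all $\mathbf s$ of length $1,\dots,k$. By (7) we can choose $\ell$ so that $\{\rho\le R\}\subset\Omega_T$ a.s. The events $\Omega_t$ decrease, and $\Omega_t\in\sigma(x_s:s\le t)$.

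For $\kappa\ge1$ and $a\ge e^{\kappa T}$ set
$$\lambda_t=e^{\kappa t},\qquad\partial_s=\lambda_s^{1/2}\nabla_s,\qquad|f|_a^2=\sum_{j=0}^k\binom kja^{-j}|\partial^jf|^2 .$$
Since $P_t$ depends only on the past,
$$|\partial^jP_t|\le\ell\,(\lambda_t/\kappa)^{j/2}\quad\text{on }\Omega_t,\qquad1\le j\le k.\tag{8}$$

Let $f=c+I(w)$, where $c\in K$, $w=PZ$ and $Z\in\mathcal S(H\otimes K)$ is adapted. Write $\tilde\partial=P_t\partial$, with $P_t$ acting on the $\mathbb R^m$ index of $w_t$. Iterating (5) gives
$$\partial_{s_1}\cdots\partial_{s_j}f=\sum_{i=1}^j\lambda_{s_i}^{1/2}\big(\partial_{s_1}\cdots\partial_{s_{i-1}}\tilde\partial_{s_{i+1}}\cdots\tilde\partial_{s_j}w_t\big)_{t=s_i}+\int_{\max\mathbf s}^T\tilde\partial_{s_1}\cdots\tilde\partial_{s_j}w_t\,dB_t .$$
The $i$-th term is $\mathcal F_{s_i}$-measurable and vanishes unless $s_i=\max\mathbf s$. So all $j+1$ terms are orthogonal, and
$$\mathbb E|f|_a^2=|c|^2+\int_0^T\mathbb E\gamma_t\,dt,\qquad\gamma_t=\sum_{j=0}^k\binom kja^{-j}\Big(|\tilde\partial^jw_t|^2+\lambda_t\sum_{i=1}^j|\partial^{i-1}\tilde\partial^{j-i}w_t|^2\Big).\tag{9}$$

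Suppose $Z$ vanishes after time $r$. On $\Omega_r$ we may then insert $1_{\Omega_t}$ in each term of the expansion without changing it. This gives the local version
$$\mathbb E\,1_{\Omega_r}|f|_a^2\le|c|^2+\int_0^r\mathbb E\,1_{\Omega_t}\gamma_t\,dt.\tag{10}$$

We estimate $\gamma_t$ pointwise on $\Omega_t$. Put
$$\eta=\frac{\lambda_t}a,\quad\varepsilon=\Big(\frac\eta\kappa\Big)^{1/2},\quad z_j=a^{-j/2}\partial^jZ_t,\quad z=|Z_t|_a,\quad q^2=\sum_j\binom kj|Q_tz_j|^2 .$$
The constants below do not depend on $\kappa$, $a$, $t$, $K$ or $Z$.

Expand $\tilde\partial^jw_t=P_t\partial P_t\cdots\partial(P_tZ_t)$ by the Leibniz rule. By (8), each derivative falling on a projection costs a factor $O(\varepsilon)$. Consider the terms with exactly one such derivative. Since $P_t(\partial P_t)P_t=0$, such a term vanishes unless the derivative falls on the innermost projection. In that case it has the form $P_t(\partial P_t)Q_t\,\partial^{j-1}Z_t$. Therefore
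$$a^{-j/2}\tilde\partial^jw_t=P_tz_j+O(\varepsilon q+\varepsilon^2z).$$
For the other terms of $\gamma_t$ the cruder estimate
$$a^{-(j-1)/2}\partial^{i-1}\tilde\partial^{j-i}w_t=P_tz_{j-1}+O(\varepsilon z)$$
is enough. Using $j\binom kj=(k-j+1)\binom k{j-1}$, we get
$$\gamma_t=\sum_j\binom kj\big(1+(k-j)\eta\big)|P_tz_j|^2+O\big(\varepsilon qz+(\varepsilon^2+\varepsilon\eta)z^2\big).$$

Compare this with
$$\Gamma=(1+\eta)^k|Z_t|^2_{a+\lambda_t}=\sum_j\binom kj(1+\eta)^{k-j}|z_j|^2\ \ge\ z^2 .$$
The part removed by the projection absorbs the error of first order in $\varepsilon$:
$$\gamma_t\le\Gamma-q^2+C\varepsilon qz+C(\varepsilon^2+\varepsilon\eta)z^2\le(1+C'\eta\kappa^{-1/2})\Gamma .$$
If $Q_tZ_t=0$, differentiating this relation shows that $q=O(\varepsilon z)$. In that case also
$$\gamma_t\ge\big(1-C'\eta(\kappa^{-1/2}+\eta)\big)\Gamma .$$

Choose $\kappa$, and then $a_0$, so that $C'(\kappa^{-1/2}+\eta)\le\frac12$ for $a\ge a_0$. On $\Omega_t$ we then have
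$$\begin{aligned}\gamma_t&\le(1+\lambda_t/a)^{k+1}|Z_t|^2_{a+\lambda_t},\\ \gamma_t&\ge(1+\lambda_t/a)^{k-1}|Z_t|^2_{a+\lambda_t}\quad\text{if }Z=PZ.\end{aligned}\tag{11}$$

Let $N_\lambda$ be the operator which multiplies the $n$-th chaos kernel by $\lambda_{t_1}+\dots+\lambda_{t_n}$. It commutes with $N$, and $N\le N_\lambda\le e^{\kappa T}N$. Put
$$\Theta_a=(1+N_\lambda/a)^{1/2}.$$
Separating the largest time variable in each kernel gives, for every real $\nu$,
$$\|\Theta_a^\nu G\|^2=|\mathbb EG|^2+\int_0^T(1+\lambda_t/a)^\nu\,\|\Theta^\nu_{a+\lambda_t}G'_t\|^2dt.\tag{12}$$

Two inductions follow. Each is carried out simultaneously for all $a\ge a_0$, $r\le T$ and $K$.

First let $G$ be $\mathcal F_r$-measurable with a finite chaos expansion. Then
$$\mathbb E\,1_{\Omega_r}|\Pi G|_a^2\le\|\Theta_a^{k+1}G\|^2.\tag{13}$$
This is clear for constants. In general, (4), (10) and (11) bound the left side by
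$$|\mathbb EG|^2+\int_0^r(1+\lambda_t/a)^{k+1}\,\mathbb E\,1_{\Omega_t}|\Pi G'_t|^2_{a+\lambda_t}\,dt.$$
Since $G'_t$ has lower degree than $G$, induction and (12) give (13).

Next let $f\in\mathcal S(K)$ be $\mathcal F_r$-measurable and vanish off $\Omega_r$. Then
$$\|\Theta_a^{k-1}f\|^2\le\mathbb E|f|_a^2.\tag{14}$$
Indeed, for $t\le r$ the integrand $f'_t=\mathbb E(D_tf|\mathcal F_t)$ vanishes off $\Omega_t$, and so do its derivatives. Also $f'=Pf'$. By (9) and (11),
$$\mathbb E|f|_a^2\ge|\mathbb Ef|^2+\int_0^r(1+\lambda_t/a)^{k-1}\,\mathbb E|f'_t|^2_{a+\lambda_t}\,dt.$$
Let $E_n$ project onto the chaoses of order less than $n$, so that $E_0=0$ and $(E_{n+1}f)'=E_nf'$. Induction on $n$ and (12) give $\|\Theta_a^{k-1}E_nf\|^2\le\mathbb E|f|_a^2$. Letting $n\to\infty$ proves (14).

For one derivative we need a bound with no loss of order. Take $k=1$, $\kappa\ge\max(1,2\ell^2)$, and $f$ as in (14). Since $Q_t\partial f'_t=(\partial P_t)f'_t$, formulae (5) and (8) give
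$$\|\partial f\|^2=\int_0^T\big(\lambda_t\|f'_t\|^2+\|P_t\partial f'_t\|^2\big)dt\ge\int_0^T\big(\tfrac12\lambda_t\|f'_t\|^2+\|\partial f'_t\|^2\big)dt.$$
We also have $\|N_\lambda^{1/2}G\|^2=\int_0^T(\lambda_t\|G'_t\|^2+\|N_\lambda^{1/2}G'_t\|^2)\,dt$. The same induction now gives $\|N_\lambda^{1/2}f\|^2\le2\|\partial f\|^2$. Hence:

**(D1)** *If $f\in\mathcal S$ vanishes off $\{\rho\le R\}$, then $\|Df\|\le C_R\|\nabla f\|$.*

**Remark:** Under condition $(M_0)$, the global form of (D1) is the pull-back theorem of [EL07]. Conditioning the chaos expansion term by term is also used in [EL].

---

**E.** Let $\Lambda=(1+N)^{1/2}$. For $s\in\mathbb R$ let $\mathbb H^s$ be the Wiener–Sobolev space with norm $\|G\|_s=\|\Lambda^sG\|$, for scalar or Hilbert space valued $G$.

By a *local operator* we mean one of the form $p=\vartheta\Pi$. Here $\vartheta$ vanishes off some set $\{\rho\le R\}$, and is a tame scalar, a tame Hilbert–Schmidt operator, or a sum of the two. The adjoint $p^*=\vartheta^*\Pi$ is again local. Put $c=1+\operatorname{ess\,sup}\|\vartheta\|_{\rm op}$.

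Given an integer $n\ge4$, apply §D with $k=4n+1$. The resulting $\kappa$ depends on $\vartheta$ only through $R$. After increasing $a_0$, the Leibniz rule gives $|\vartheta f|_a\le c\,1_{\Omega_T}|f|_a$ for $a\ge a_0$. By (13) and (14),
$$\|\Theta_a^{4n}pG\|\le c\,\|\Theta_a^{4n+2}G\|,\qquad a\ge a_0,\tag{15}$$
for $G$ with a finite chaos expansion, and likewise for $p^*$. What matters is that $c$ does not depend on $n$.

Fix $a\ge a_0$ and write $\Theta=\Theta_a$. Let $1\le u\le v$ and $y=2-u^{-2}$. The operator
$$\Theta_{au^2}^2=1+(\Theta^2-1)/u^2$$
is at most $y$ on the spectral subspace $\{\Theta\le u\}$. On $\{\Theta\ge v\}$ it is at least $y+(v/u)^2-1\ge yv/u$. So (15), with $au^2$ in place of $a$, gives
$$\|1_{\Theta\ge v}\;p\;1_{\Theta\le u}\|\le2c\,(u/v)^{2n}.$$

For $i\ge0$ let $\pi_i$ be the spectral projection of $\Theta$ for $[e^{i/n},e^{(i+1)/n})$. The last bound, for $p$ and $p^*$, yields $\|\pi_ip\pi_j\|\le2c\,e^{2-2|i-j|}$. Hence, after complexifying,
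$$\|\pi_i\Theta^zp\,\Theta^{-z}\pi_j\|\le2c\,e^{3-|i-j|},\qquad|\mathrm{Re}\,z|\le n.$$
Schur's test gives
$$\|\Theta^zp\,\Theta^{-z}\|\le100\,c,\qquad|\mathrm{Re}\,z|\le n.\tag{16}$$

The operators $\Theta$ and $\Lambda$ commute and are comparable, and $n$ is arbitrary. So $p$ is bounded on every $\mathbb H^s$. Its norm there involves no choice of $n$, $\kappa$ or $a$.

Now let $s\in\{-1,0,1\}$ and $|\mathrm{Re}\,z|\le n/2$. Imaginary powers of $\Theta$ and $\Lambda$ are unitary. The three lines theorem, applied between finite chaos vectors, therefore gives
$$\|\Lambda^s\Theta^zp\,\Theta^{-z}\Lambda^{-s}\|\le\|\Lambda^{2s}p\,\Lambda^{-2s}\|^{1/2}\,\|\Theta^{2z}p\,\Theta^{-2z}\|^{1/2}\le C_p,$$
where $C_p$ depends on $p$ alone. By Cauchy's estimate, the derivative in $z$ of the operator on the left has norm at most $4C_p/n$ for $z\in[-1,0]$. Taking $n$ large, we obtain:

**(E1)** *Every local operator is bounded on every $\mathbb H^s$. Given finitely many local operators and $\epsilon>0$, there are $\kappa$ and $a_0$ such that each of them satisfies*
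$$\|\Theta_a^{-1}p\,\Theta_a-p\|_{\mathbb H^s\to\mathbb H^s}\le\epsilon,\qquad a\ge a_0,\quad s=-1,0,1.$$

**Remarks:** (i) Problem 2 of [EL] asks whether $\Pi$ itself preserves $\mathbb H^1$. Statement (E1) gives the localised assertion at all orders. The global assertion is neither needed nor claimed.

(ii) Conjugation by a weight, here and in §F, follows the idea of Combes and Thomas.

---

**F.** To prove Theorem 1 it suffices to show that $(1+\mathcal L)\mathrm{Cyl}$ is dense. Let $f\in L^2(\mu)$ be orthogonal to it. By continuity of $\mathcal L$ on $\mathcal S$,
$$\mathbb E\,f(\phi+\mathcal L\phi)=0,\qquad\phi\in\mathcal S_0.\tag{17}$$

We first show that $F=\chi_Rf$ lies in $\mathbb H^1$. Introduce the local operators $p=\chi_{2R}\Pi$ and $q=\chi_{4R}\mathcal M\Pi$, and set
$$\mathcal A=p\,\delta\,q\,D\,p+(1-p)\Lambda^2(1-p)+1 .$$
This operator is symmetric, and by (E1) it is bounded from $\mathbb H^s$ to $\mathbb H^{s-2}$ for every $s$.

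Let $G$ be a polynomial in increments of $B$. Such $G$ are dense in every $\mathbb H^s$. Then $\phi=pG$ lies in $\mathcal S_0$ and vanishes off $\{\rho\le4R\}$, and
$$\langle G,\mathcal AG\rangle=\mathbb E\langle\nabla\phi,\mathcal M\nabla\phi\rangle+\|(1-p)G\|_1^2+\|G\|^2 .$$
By admissibility and (D1), the first term dominates a multiple of $\|D\phi\|^2$. So $\langle G,\mathcal AG\rangle\ge2\alpha\|G\|_1^2$ for some $\alpha>0$, and therefore
$$\|\mathcal AG\|_{-1}\ge2\alpha\|G\|_1,\qquad G\in\mathbb H^1.\tag{18}$$

Since $pF=F$, we have $\langle F,\mathcal AG\rangle=\mathbb E\,f\chi_R(\mathcal L\phi+\phi)$ for polynomial $G$. The product rules give
$$\chi_R\mathcal L\phi=\mathcal L(\chi_R\phi)+\langle\mathcal M\nabla\chi_R,\nabla\phi\rangle-\Pi\delta(\phi\,\mathcal M\nabla\chi_R).$$
Apply (17) to $\chi_R\phi$. This leaves
$$\langle F,\mathcal AG\rangle=\mathbb E\,f\Big(\langle\mathcal M\nabla\chi_R,\nabla pG\rangle-\delta\big((\mathcal M\nabla\chi_R)\,\Pi G\big)\Big).$$
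Both $p$ and $(\mathcal M\nabla\chi_R)\Pi$ are local operators. By (E1) the right side is bounded by $C\|f\|\,\|G\|_1$. Thus $\mathcal AF\in\mathbb H^{-1}$.

On chaos kernels one sees that $D_t\Theta_a=(\Theta_a^2+\lambda_t/a)^{1/2}D_t$. Hence $\Theta_a^{\mp1}D\Theta_a^{\pm1}-D$ has norm at most $\lambda_T/a$ from $\mathbb H^1$ to $\mathbb H^0$. By duality the same bound holds for $\Theta_a^{-1}\delta\Theta_a-\delta$ from $\mathbb H^0$ to $\mathbb H^{-1}$.

Conjugate $\mathcal A$ factor by factor and use (E1). For a suitable $\kappa$ and all large $a$,
$$\|\Theta_a^{-1}\mathcal A\Theta_a-\mathcal A\|_{\mathbb H^1\to\mathbb H^{-1}}\le\alpha .$$
We may apply (18) to $\Theta_a^{-1}F\in\mathbb H^1$. This gives
$$\alpha\|\Theta_a^{-1}F\|_1\le\|\Theta_a^{-1}\mathcal AF\|_{-1}\le\|\mathcal AF\|_{-1}.$$
Letting $a\to\infty$, we conclude:

**(F1)** *If $f\in L^2(\mu)$ satisfies (17), then $\chi_Rf\in\mathbb H^1$ for every $R$.*

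It remains to show that $f=0$. Now put $F=\chi_{2R}f\in\mathbb H^1$, and take $\phi=\chi_R\Pi G$ with $G$ polynomial. Since $\chi_{2R}=1$ and $D\chi_{2R}=0$ on $\{\rho\le2R\}$, we have $\mathcal L\phi=\chi_{2R}\mathcal L\phi$. So (17) becomes
$$\mathbb E\big(F\phi+\langle\nabla F,\mathcal M\nabla\phi\rangle\big)=0 .$$
By (E1) this extends to all $G\in\mathbb H^1$.

As in Kato's inequality, let $\psi(y)=\sqrt{1+y^2}$ and choose $G=\psi'(F)$. Then
$$\mathbb E\,\chi_RF\psi'(F)+\mathbb E\,\chi_R\psi''(F)\langle\nabla F,\mathcal M\nabla F\rangle+\mathbb E\,\psi(F)\,\mathcal L\chi_R=0 .$$
The middle term is non-negative, so
$$\mathbb E\,\frac{\chi_Rf^2}{\sqrt{1+f^2}}\le\|\psi(f)\|\,\|\mathcal L\chi_R\| .$$
By (C1) the right side tends to $0$ as $R\to\infty$. Hence $f=0$, and Theorem 1 is proved. ∎

For Theorem 2 take $\mathcal M=1$. The pairs $(f,u)$ satisfying (3) form a closed subspace of $L^2(\mu)\oplus L^2(\mu;H)$. By (2) it contains the graph of $\bar\nabla$.

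Condition (3) says that $\mathbb E\langle u,v\rangle=\mathbb E\,f\delta v$ for $v=gh$. It therefore holds for all $v\in\mathcal S_0(H)$. By (B1) this includes $v=\nabla\phi$ with $\phi\in\mathrm{Cyl}$.

If such a pair is orthogonal to the graph of $\bar\nabla$, then
$$0=\mathbb E\,f\phi+\mathbb E\langle u,\nabla\phi\rangle=\mathbb E\,f(\phi+\mathcal L\phi),\qquad\phi\in\mathrm{Cyl}.$$
So $f=0$ by Theorem 1, and then $u=0$ by (3). The subspace thus equals the graph. ∎

**Remark:** By (2) and Theorem 2, every bounded $C^1$ function on path space with bounded derivative lies in $\mathrm{Dom}\,\bar\nabla$. This question was also left open in [EL07] and [EL]. Every $x$-measurable $f\in\mathbb H^1$ lies there too, since it satisfies (3) with $u=\Pi Df$.

---

**G.** Finally we prove Theorem 3. On the torus $(\mathbb R/2\pi\mathbb Z)^2$ consider
$$dx^1=dB^1,\qquad dx^2=\sigma(x^1)\,dB^2,\qquad x_0=0,\qquad\sigma(y)=\sin^4y .$$
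The Itô and Stratonovich forms agree. The coefficients are analytic and satisfy Hörmander's condition, and the rank drops where $\sin x^1=0$.

Almost surely $\sigma(x^1_t)\ne0$ for almost every $t$. So $x$ determines $B$, and $\beta=B$, $\Pi=1$, $\nabla=D$. Formula (2) still holds, and $\nabla^*\nabla=N$ on $\mathrm{Cyl}$.

Put $\theta(y)=\operatorname{sgn}\sin y$ and
$$\tilde B=\Big(B^1,\int_0^\cdot\theta(x^1_t)\,dB^2_t\Big).$$
This is a Brownian motion generating the same $\sigma$-field as $B$. The process $x$ solves the same equation driven by $\tilde B$, with $\sigma$ replaced by the $C^3$ function $\theta\sigma$.

Let $\tilde D$ and $\tilde N$ be the operators belonging to $\tilde B$. Then $\mathrm{Cyl}\subset\mathrm{Dom}\,\tilde N$. For $s<t$,
$$\tilde D^1_sx^2_t=\int_s^t\sigma'(x^1_r)\,dB^2_r=D^1_sx^2_t,\qquad\tilde D^2_sx^2_t=\theta(x^1_s)\,D^2_sx^2_t .$$
Hence $|\tilde Df|=|Df|$ on $\mathrm{Cyl}$. By polarisation and density, $N$ and $\tilde N$ agree on $\mathrm{Cyl}$. Both are self-adjoint and generate Markov semigroups.

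Consider
$$f=B^2_T=\int_0^T\theta(x^1_t)\,d\tilde B^2_t .$$
It lies in the first chaos of $B$. It does not lie in the first chaos of $\tilde B$, because its integrand is not deterministic. So $N\ne\tilde N$, and both essential self-adjointness and Markov uniqueness fail.

This $f$ satisfies (3) with $u=Df$. If it belonged to $\mathrm{Dom}\,\bar\nabla$, approximation by cylindrical functions would give $\|\tilde Df\|^2=\|Df\|^2=T=\operatorname{Var}f$. Equality in the Gaussian Poincaré inequality would then put $f$ in the first chaos of $\tilde B$. So Theorem 2 fails as well. ∎

---

### Version française abrégée

Soit $\mu$ la loi d'une diffusion de rang constant sur une variété compacte. En donnant aux temps tardifs un poids prépondérant dans l'opérateur de nombre, on obtient des régularisations qui commutent presque avec le filtrage, convenablement localisé, du bruit redondant. On en déduit que $\nabla^*\nabla$ est essentiellement auto-adjoint sur les fonctions cylindriques, puis que la formule (3) caractérise le domaine du gradient. Un exemple sur le tore montre que ces résultats peuvent tomber en défaut lorsque le rang varie.

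### References

[Aco94] E. Acosta. On the essential selfadjointness of Dirichlet operators on group-valued path space. *Proc. Amer. Math. Soc.* 122 (1994), 581–590.

[CGT] L.-J. Cheng, E. Grong and A. Thalmaier. Functional inequalities on path space of sub-Riemannian manifolds and applications. arXiv:1912.03575.

[DR92] B. K. Driver and M. Röckner. Construction of diffusions on path and loop spaces of compact Riemannian manifolds. *C. R. Acad. Sci. Paris, Sér. I* 315 (1992).

[EL] K. D. Elworthy and X.-M. Li. Intertwining and the Markov uniqueness problem on path spaces. arXiv:1911.10969.

[EL07] K. D. Elworthy and X.-M. Li. Itô maps and analysis on path spaces. *Math. Z.* 257 (2007). arXiv:math/0605089.

[ELL96] K. D. Elworthy, Y. Le Jan and X.-M. Li. Integration by parts formulae for degenerate diffusion measures on path spaces and diffeomorphism groups. *C. R. Acad. Sci. Paris, Sér. I* 323 (1996). arXiv:1911.09739.

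[ELL99] K. D. Elworthy, Y. Le Jan and X.-M. Li. *On the Geometry of Diffusion Operators and Stochastic Flows.* Lecture Notes in Math. 1720, Springer, 1999.

[EY93] K. D. Elworthy and M. Yor. Conditional expectations for derivatives of certain stochastic flows. *Sém. de Prob. XXVII*, Lecture Notes in Math. 1557, Springer, 1993, 159–172.

[FH] P. K. Friz and M. Hairer. *A Course on Rough Paths.* 2nd edition, Springer, 2020.

[Nua] D. Nualart. *The Malliavin Calculus and Related Topics.* 2nd edition, Springer, 2006.

[Üst] A. S. Üstünel. Malliavin calculus for degenerate diffusions. arXiv:2012.07316.
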